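\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\chap}[2]{\bigskip\begin{center}{\Large\bf Chapter #1\\[4pt]#2}\end{center}}

\begin{document}
\title{\bf On the failure of the ergodic hypothesis for Fermi--Pasta--Ulam chains in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider unpinned chains of identical particles with nearest neighbor force law $F(r)=r+\alpha r^2+\beta r^3$, $\alpha^2>3\beta>0$, or more generally with a generic non-monotone analytic force law. We prove that, for an infinite sequence of lengths $N$, the invariant tori of maximal dimension of the periodic chain fill a set of volume at least $e^{-C_*N}$, with $C_*$ independent of $N$. On these tori all velocities stay uniformly small. It follows that the infinite chain has a translation invariant stationary state of finite specific entropy which is not a mixture of Gibbs states. Thus the ergodic hypothesis, in the form in which it is used to derive hydrodynamics, is false for these chains.

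The main obstacle is sound: an unpinned chain has extended waves of arbitrarily low frequency. We remove them by using fast local vibrations to tune the effective stiffness of a hierarchy of bonds to zero. The small divisors are controlled, uniformly in $N$, by fractional moments and the Lov\'asz local lemma.
\end{abstract}

\tableofcontents

\chap{I}{Introduction}

\section{The dynamics of long chains}

We study the system
\begin{equation}\label{eq}
\ddot q_n=F(q_{n+1}-q_n)-F(q_n-q_{n-1}),
\end{equation}
written in the variables $r_n=q_{n+1}-q_n$ and $v_n=\dot q_n$, for $n\in\Z$ or $n\in\Z/N\Z$. Fermi, Pasta and Ulam \cite{FPU} expected that a nonlinear force law would drive the chain to thermal equilibrium, and they observed nearly quasi-periodic motion instead. Since then a central question has been whether such motion is an effect of finite size, or whether it obstructs thermalization as $N\to\infty$ at fixed energy per particle.

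For fixed $N$, KAM theory applies at low energy, as shown by Rink \cite{Rink} and Henrici and Kappeler \cite{HK}, but the energy threshold depends on $N$. For short range chains of rotators Wayne \cite{Wayne} obtained a threshold which is a negative power of $N$. The full-dimensional tori of Fr\"ohlich, Spencer and Wayne \cite{FSW}, P\"oschel \cite{Po} and Dolgopyat, Fayad and Paradela \cite{DFP} live on infinite lattices, but their amplitudes or masses decay at infinity. At positive energy per particle, adiabatic invariants control \eqref{eq} for long but finite times \cite{MBC,GMMP}. We refer to \cite{BCM} for a recent survey.

Our starting point is the work of Kriecherbauer \cite{Kr}, who constructed non-decaying quasi-periodic travelling waves of the infinite chain for generic analytic force laws, and who pointed out that the questions of \cite{FPU} on ergodicity and thermalization were unresolved. These waves depend on finitely many parameters. Their specific entropy is $-\infty$, so they do not conflict with statistical mechanics.

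The hypothesis which statistical mechanics does need is called \emph{macro-ergodicity}: every translation invariant stationary state of finite specific entropy is a mixture of Gibbs states. It is the missing input in the derivation of the Euler equations by the method of Olla, Varadhan and Yau \cite{OVY}. Fritz, Funaki and Lebowitz \cite{FFL} proved it for chains with added noise. Without noise it fails for the harmonic and Toda chains, but non-ergodic behavior has been expected to disappear at $N=\infty$ apart from such special cases; see the discussion in \cite{Ber}.

We show that macro-ergodicity fails for an open set of force laws which includes Fermi--Pasta--Ulam polynomials. The reason is that KAM tori of maximal dimension survive the thermodynamic limit with finite specific entropy.

\section{Statement of the main result}

\subsection{Macro-ergodicity}

Let $F$ be continuous and $V'=F$. The Gibbs states are the product measures whose one-site densities are proportional to $\exp(-(\frac12(v-\bar v)^2+V(r)-Pr)/\Theta)$. A probability measure on $(\R^2)^\Z$ is \emph{regular} if the relative entropy of its restriction to $n$ consecutive sites, with respect to a Gibbs state, is $O(n)$. The chain is \emph{macro-ergodic} if each regular measure which is invariant under shifts and under \eqref{eq} is a mixture of Gibbs states \cite{Ber}.

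\subsection{Assumptions}

\noindent{\bf Assumption A1.} \emph{$F$ is real analytic near two points $r_0$, $r_*$, and}
\[
F(r_0)=F(r_*),\qquad F'(r_0)>0,\qquad F'(r_*)=0\ne F''(r_*).
\]
After adding a constant to $F$ and rescaling $q$ and time, we may then assume
\begin{equation}\label{normal}
F(r_*+u)=u^2+\beta_*u^3+O(u^4),\qquad F(r_0+u)=u+\alpha_0u^2+\beta_0u^3+O(u^4).
\end{equation}

\noindent{\bf Assumption A2} (non-degeneracy).
\begin{equation}\label{tau}
\tau:=\tfrac{69}2\beta_0-\tfrac32\beta_*-\tfrac{151}3\alpha_0^2-\tfrac{10}3\alpha_0-\tfrac{293}{60}\ne0 .
\end{equation}

If $F$ is analytic and $F(r)\to\pm\infty$ as $r\to\pm\infty$, then A1 holds as soon as $F$ has a non-degenerate critical point whose critical value is taken at no other critical point. \emph{Both assumptions hold for $F(r)=r+\alpha r^2+\beta r^3$ whenever $\alpha^2>3\beta>0$} (section \ref{ass}).

\subsection{The theorems}

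\begin{Theorem}\label{T1}
Assume A1 and A2 and let $\varepsilon_0>0$. There are a constant $C_*$ and infinitely many $N$ for which the phase space $\{(r,v)\in\R^{2N}:\sum v_n=0\}$ of the periodic chain contains a compact set $\cK_N$ with the following properties.
\begin{itemize}
\item[(a)] $\cK_N$ is a union of invariant tori of dimension $N-1$ on which the flow is linear.
\item[(b)] $\operatorname{vol}\cK_N\ge e^{-C_*N}$.
\item[(c)] On $\cK_N$ one has $|v_n|\le\varepsilon_0$ and $\operatorname{dist}(r_n,\{r_0,r_*\})\le\varepsilon_0$ for all $n$.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{T2}
Assume A1 and A2, and that Gibbs states exist. Then the infinite chain has a regular, shift invariant, stationary probability measure under which $\sup_n|v_n|\le2\varepsilon_0$ almost surely. The chain is therefore not macro-ergodic. This applies to the Fermi--Pasta--Ulam chain for all $\alpha^2>3\beta>0$.
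\end{Theorem}

\begin{Remark}
The exponential order in (b) is optimal for sets satisfying (c) with small $\varepsilon_0$. The theorems do not say that a typical thermal configuration is quasi-periodic. The proof uses the non-monotonicity of $F$ in an essential way, and we do not settle the case $F'>0$.
\end{Remark}

\section{Overview of the analysis}

By A1, any pattern of \emph{stiff} bonds of length $r_0$ and \emph{soft} bonds of length $r_*$ is an equilibrium. We call the soft bonds \emph{links}. Suppose that a link under tension $b^2$ is shaken rapidly by its neighbors, with variance $S$. Its mean elongation $X$ then feels the averaged potential
\begin{equation}\label{link}
\tfrac13X^3+(S-b^2)X .
\end{equation}
For $S<b^2$ there is a stable equilibrium with stiffness $2\sqrt{b^2-S}$. The stiffness can thus be adjusted, down to zero, by the action of a neighboring vibration. This is a relative of the Kapitza effect.

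At stage $m$ of the construction the chain consists of \emph{blocks} of $N_m$ particles. Their internal motion is quasi-periodic to high accuracy, and they are joined by links tuned to zero stiffness. We give a very small stiffness to all links except every $K_m$-th one. The remaining links are retuned to zero stiffness, so the new acoustic modes are confined to the new, larger blocks. After these modes have been averaged out, the remaining links again have potentials of the form \eqref{link}. Stage $m$ costs an entropy of order $A^m$ per link. This is summable because the density of links decreases faster than exponentially.

The small divisors cause a second difficulty. There are exponentially many harmonics on $n$ sites, so some divisors are exponentially small in $n$, and Diophantine conditions would cost a fixed amount of analyticity at each step. Instead we measure series by the sum of the $p$-th powers of their coefficients, with $p$ small, and leave resonant terms in the remainder. Their total $p$-th power is small on average over the actions. The local lemma makes it small at all sites at once.

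The iteration with nested domains and several time scales follows Arnold \cite{Ar}, and the non-degeneracy condition is of R\"ussmann's type \cite{Ru}. The use of fractional moments against small divisors comes from localization theory \cite{AM,Im}. We use two results without proof.

\smallskip\noindent\emph{Sublevel sets} \cite{CCW}. For each partial derivative $\partial$ of order at least one in $n$ variables there are $C,e_0>0$ such that $|\{|u|\le\gamma\}|\le C\gamma^{e_0}$ for every smooth real $u$ on $[0,1]^n$ with $|\partial u|\ge1$.

\smallskip\noindent\emph{Local lemma} \cite[Lemma 5.1.1]{AS}. Suppose each of $N$ events is independent of the family of all but at most $\Delta$ of the others, and has probability at most $x(1-x)^\Delta$. Then with probability at least $(1-x)^N$ none occurs.

\smallskip
Chapter II contains the induction, and chapter III deduces the theorems. The appendix contains three explicit computations.

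\chap{II}{The Small Divisor Problem}

\section{Notation and definitions}

\noindent{\bf A) Constants.}
The letter $c$ denotes absolute positive constants. We choose absolute constants $A_1\ll D\ll L$, then the integer $d=d(L)\ge2$ of lemma \ref{spacer}, and then $A_2\ll A$, large in terms of these. We set $p=A^{-3}$. The letter $C$ denotes constants which may depend on these choices and on $F$. Next we choose $\varepsilon$ small, then a large power of two $Q_0$, and finally $b$ small. No constant depends on $m$ or on $N$.

Let $c_1$ and $c_2$ be the absolute constants fixed in section \ref{first}. Put
\[
N_0=1,\quad \delta_0=b,\quad h_0=b^{9/10},\quad K_0=b^{-\varepsilon},\quad \kappa_0=c_1|\log b|,\quad \sigma_0=\log K_0 .
\]
Put $N_1=L+4$ and $s_1=b^{c_2}$. For $m\ge1$ let $K_m$ be the power of two in $[\log^2s_m,2\log^2s_m)$, and
\begin{gather*}
s_{m+1}=s_m^A,\qquad \delta_m=s_m^{A_1},\qquad N_{m+1}=K_mN_m,\qquad Q_m=K_{m+1},\\
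h_m=(bN_1/N_m)^{1/2},\qquad \kappa_m=1/N_m,\qquad\sigma_m=1+2^{-m}.
\end{gather*}
For $m\ge0$ put $\varrho_m=K_m^{-C_1}$, with $C_1$ so large that the errors $O(\varrho_mK_m^C)$ below are negligible. Since $\log N_m$ grows like $m^2$ and $|\log s_m|$ like $A^m$, we have
\begin{equation}\label{tame}
K_0^C\le b^{-1/100};\qquad (2^mN_{m+2})^C\le s_m^{-1},\quad h_mK_m^C\le2^{-m},\quad e^{-K_m/C}\le s_m^C\quad(m\ge1).
\end{equation}
The length of the chain is $N=N_{m_*}$, where $m_*\ge2$ is arbitrary.

\medskip\noindent{\bf B) Norms.}
We use Fourier--Taylor series in angles $\theta$ and in further variables. Each variable is attached to a \emph{site} in $\Z/N\Z$, with boundedly many variables per site. A norm is specified by a \emph{radius} for each non-angular variable, a \emph{width} $\sigma$ and a \emph{rate} $\kappa$. The size $|M|$ of a monomial $M=e^{ik\cdot\theta}y_1\cdots y_j$ is $e^{\sigma|k|_1}$ times the product of the radii of $y_1,\dots,y_j$. For $f=\sum f_MM$ and a site $n$ we set
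\[
\|f\|_n^p=\sum_M\big(|f_M|\,|M|\,e^{\kappa d_n(M)}\big)^p,
\]
where $d_n(M)$ is the largest distance from $n$ to a variable of $M$. The same formula defines $\|f\|_S$ for a set $S$ of sites. The $p$-th power of each norm is subadditive.

A \emph{Hamiltonian} comes with a decomposition $H=\sum_nH_n$, and $\|H\|=\max\|H_n\|_n$. A \emph{family} $(g_y)$ is indexed by objects with sites, and $\|g\|=\max\|g_y\|_y$. For the $(i,j)$ entry of a \emph{matrix} we replace $d_n(M)$ by the maximum of $|i-j|$ and of $|i-y|+|y-j|$ over the variables $y$ of $M$. The $p$-th power of the matrix norm is the largest row or column sum of the $p$-th powers of the norms of the entries. For a vector field $g$ let $|g|=\max\|g_y\|_y/\text{radius}(y)$, where angles have radius one.

Coefficients may depend on an \emph{auxiliary parameter}. In that case $|f_M|$ means the supremum over the parameter. Integration in such a parameter and the Schwarz lemma can then be applied coefficient by coefficient.

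\begin{Lemma}\label{calc}
(a) The norms $\|\cdot\|_n$, $\|\cdot\|_S$ and the matrix norm are submultiplicative. Matrices act boundedly on families. The diagonal of a matrix is a family of twice the rate.

(b) Substitute for each variable a series whose norm at the site of that variable is at most its radius (at most $e^\sigma$ for $e^{\pm i\theta}$). This does not increase $\|f\|_n$. It does not increase matrix norms if the substituted family has twice the rate.

(c) Multiply the radii by $1-\Delta$ and decrease the width by $\Delta$. The derivative of $f$ along $g$ then has norm at most $C\Delta^{-C}|g|\,\|f\|_n$. If $|g|\le\Delta^C/C$, the flow of $g$ up to time one is a substitution as in (b), with relative displacement at most $|g|$.

(d) If moreover the rate is divided by five, then the gradient and Hessian of a Hamiltonian, and the Jacobian of a family, multiplied by the corresponding radii, are bounded by $C(\Delta\min(\kappa,1))^{-C}$ times its norm. The power of $\kappa$ is absent if each interval of length $1/\kappa$ contains at most $C$ sites with $H_n\ne0$.
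\end{Lemma}

\begin{proof}
Parts (a) and (b) follow from the triangle inequality for distances. Differentiating a monomial of total degree $j$ (including $|k|_1$) once or twice yields at most $j^2$ monomials, with factors at most $j^2$. These are absorbed by the reduction of radii and width. This gives the first claim of (c), and hence Lipschitz bounds for substitution. The flow is obtained by Picard iteration, with time as auxiliary parameter. For (d), if a monomial of $H_n$ contains $i$ and $j$, then $|n-i|\le d_n(M)$ and $|i-y|+|y-j|\le4d_n(M)$. A fifth of the rate thus remains for the summation over $n$.
\end{proof}

In particular, Neumann series and the contraction principle are available in these norms.

\medskip\noindent{\bf C) Charts.}
A \emph{chart} has a set $\Lambda$ of links, which cut the ring into blocks. Its variables are angles $\theta$, parameters $\xi$, complex variables $z$ (with their conjugates), variables $X_i,w_i$ for $i\in\Lambda$ with $\sum w_i=0$, and variables $Y_i$ for some or all links. One should think of $X_i$, $w_i$ and $Y_i$ as the elongation, the relative velocity and the tuning action of link $i$. The only nonzero Poisson brackets are
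\[
\{z,\bar z\}=-i,\qquad\{X_i,w_j\}=B_{ij},\qquad \{\theta,\xi\},\quad\{\theta,Y\},\quad\{\theta,X\}.
\]
Here $B$ is the Laplacian on $\Lambda$ whose conductances are the inverse block masses. The last three brackets depend on $\xi$ only, and there is a family $\bar x(\xi)$ such that $x=X+\bar x(\xi)$ commutes with $\theta$. Phase space volume is a constant multiple of Lebesgue measure in the chart.

We write $T$ for the kinetic energy of the blocks. It satisfies $\{X_i,T\}=w_i$ and commutes with all other variables. We never need a norm for $T$, since it enters only through the derivation $\{\cdot,T\}=w\cdot\partial_X$.

All Hamiltonians of the chain will be real and invariant under $(\theta,w,z)\mapsto(-\theta,-w,\bar z)$. All generating functions will be odd under this involution, so the invariance persists. The \emph{harmonic} of a monomial containing $e^{ik\cdot\theta}z^{l}\bar z^{l'}$ is $(k,l'-l)$. A series is \emph{normal} if all its harmonics vanish. We give \emph{weight} one to $X,w,z,\bar z$, weight two to $Y$, and weight zero to $\theta,\xi$.

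If $Z$ does not depend on $\theta$, its \emph{frequency vector} $\omega(\xi)$ consists of the functions $\{\theta,Z\}$ and the coefficients of $|z|^2$, evaluated at $X=w=Y=z=0$.

\section{The induction statement}

The \emph{box} of a chart at stage $m\ge1$ is the real set on which $|\xi|\le1-2^{-m}$ and $|X|,|w|,|Y|,|z|\le s_m$, in the maximum norm.

\medskip\noindent{\bf Statement $(\mathcal{IS})_m$.} \emph{There are finitely many charts which embed their boxes disjointly in phase space. If $m\le m_*$, the links are at the multiples of $N_m$, and each has a variable $Y_i$. If $m>m_*$, there are only the variables $\theta,\xi$. In each chart the Hamiltonian is $T+Z+R$ with $Z$ normal. With width $\sigma_m$, rate $\kappa_m$ and radius $4$ for $\xi$, the following hold.}
\begin{itemize}
\item[(1)] \emph{With radius $s_m$ for the other variables, $Z$, $\bar x$ and the matrix of brackets have norm at most $1/s_m$, and $\|R\|\le s_m^{A^2}$.}
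\item[(2)] \emph{Expand $Z$ in $X,w,Y,z$, now with radii one. The terms which are linear or quadratic in $X$ alone have norm at most $\delta_m^4$. The term $\frac12w\cdot\mu(\xi)w$ satisfies $\|\mu\|\le h_mN_m$. The terms of weight three in $(X,Y)$ are}
\[
\sum_{i\in\Lambda}\big(a_iY_iX_i+\tfrac13g_iX_i^3+E_i\big),\qquad\|E_i\|_i\le h_m,
\]
\emph{with constants satisfying $|a_i-1|,|g_i-1|\le\frac12-2^{-m-1}$.}
\item[(3)] \emph{For every real vector $k$ there is a partial derivative $\partial$ in $\xi$, of order between $1$ and $d$, such that $|\partial(k\cdot\omega)|\ge s_m|k|_\infty$ on the whole cube $|\xi|\le1$.}
\end{itemize}

\section{Turning links into oscillators}

In this section $m\ge0$ is fixed, and we omit it from $\delta,h,K,\kappa,\sigma,Q,\varrho$. Consider a chart without variables $z$. Its links are $\Lambda=\Lambda'\cup\Lambda''$, where $\Lambda''$ consists of one link at each multiple of $N_{m+1}$, and only these links have variables $Y_i$. For $m\ge1$ all blocks have mass $N_m$. For $m=0$ they are the molecules of section \ref{first}. The links in $\Lambda''$ bound the \emph{new blocks}. The indices $1$ and $2$ of block matrices refer to $\Lambda'$ and $\Lambda''$.

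Let $H=T+Z+R$ with $Z$ independent of $\theta$. We use width $\sigma$, rate $\kappa$, radius $4$ or $16$ for $\xi$, and radii $\delta^{3/4},\delta^2,\varrho\delta^2$ for $X,w,Y$. Suppose that $Z$, $\bar x$ and the brackets are bounded by $\delta^{-4}$, and that the following two conditions hold.

\smallskip\noindent{\bf (H1)} At $w=0$, $X=\delta\hat X$, $Y=\delta^2\hat Y$, with any fixed radii for $\hat X,\hat Y$,
\[
U:=\delta^{-3}(Z-Z|_{X=0})=\sum_{i\in\Lambda}\big(\tfrac13g_i\hat X_i^3-f_i\hat X_i+E_i\big),\qquad\|E_i\|_i\le Ch,
\]
and $\|\partial_w^2Z\|\le ChN_m$ at rate $\kappa/5$. Here $f_i=-a_i\hat Y_i$ for $i\in\Lambda''$, and $a_i,g_i\in[\frac12,2]$. For $i\in\Lambda'$, $f_i$ is a constant in $[1/c,c]$ plus a linear form, with bounded coefficients, in the variables $\varrho\xi$ and $\hat Y$ at the site of $i$.

\smallskip
For $i\in\Lambda'$ put $\Gamma_i(\xi)=2(g_if_i|_{\hat Y=0})^{1/2}$. The matrix $N_m\diag(\Gamma)B_{11}$ decomposes according to the new blocks. Denote its eigenvalues by $\varpi_u(\xi)^2$.

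\smallskip\noindent{\bf (H2)} The numbers $\varpi_u(0)$ lie in $[K^{-c},c]$. Any two of them which belong to the same new block, or to new blocks fewer than $Q$ apart, differ by at least $K^{-c}$.

\begin{Lemma}\label{release}
There is a change of variables, with constant Jacobian and leaving $\xi$ fixed, to a chart with links $\Lambda''$ and with one variable $z_u$ for each link in $\Lambda'$. Halve the radius of $\xi$, and use radius $t=\delta^{c}$ for $X,w,Y,z$, width $\sigma-2^{-m-3}$ and rate $\kappa'=(\log K)/N_{m+1}$. Then $H=T+Z^++R^+$, where $Z^+$ is independent of $\theta$, and the following hold.
\begin{itemize}
\item[(i)] $Z^+$, its frequencies, $\bar x$ and the brackets are bounded by $1/t$. The terms of $Z^+$ of weight at most two are
\begin{equation}\label{Z2}
Z_2=e(\xi)+\nu(\xi)\cdot Y+\sum_u\Omega_u(\xi)|z_u|^2+\tfrac12w\cdot\mu^+(\xi)w,
\end{equation}
and $\|R^+\|\le C\|R\|+\delta^{-c}(e^{-\kappa N_{m+1}/c}+K^{-Q/c})$.
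\item[(ii)] $\Omega_u=(\delta/N_m)^{1/2}(\varpi_u(\xi)+O(hK^C))$. The frequencies of the angles are the values of $\{\theta,Z\}$ at $w=0$ and at the solution of \eqref{tune} below.
\item[(iii)] $\|\mu^+\|\le ChN_m$. The terms of $Z^+$ of weight three in $(X,Y)$ are $\sum(a_i^+(\xi)Y_iX_i+\frac13g_i^+(\xi)X_i^3+E_i^+)$. With radii one for $X,Y$ and rate $1/N_{m+1}$,
\[
a_i^+-a_i=O(h),\qquad g_i^+-g_i=O(h),\qquad\|E_i^+\|_i\le ChN_m/N_{m+1}+Ce^{-\kappa N_{m+1}/c}.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
\emph{Step 1: Tuning.} Let $\cH$ be the Hessian of $U$ in $\hat X$, and let $\Sigma=\cH_{22}-\cH_{21}\cH_{11}^{-1}\cH_{12}$. We solve
\begin{equation}\label{tune}
\partial U/\partial\hat X_i=0\quad(i\in\Lambda),\qquad\Sigma_{ii}=0\quad(i\in\Lambda'')
\end{equation}
for families $\hat X(\xi),\hat Y(\xi)$. If $E=0$, a solution is $\hat X_i=(f_i/g_i)^{1/2}$ on $\Lambda'$ and $\hat X_i=\hat Y_i=0$ on $\Lambda''$. The linearization at this solution acts site by site. It is triangular, with diagonal entries $a_i$, $2g_i$ and $\Gamma_i$. By lemma \ref{calc} and the contraction principle, \eqref{tune} has a solution within $Ch$ of this one, at rate $\kappa/c$.

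At the solution, $\cH=\diag(\Gamma,0)+O(h)$ and $\eta:=-\cH_{11}^{-1}\cH_{12}=O(h)$. The quadratic form of $\cH$ in the deviations $(u_1,u_2)$ of $X$ is
\[
(u_1-\eta u_2)\cdot\cH_{11}(u_1-\eta u_2)+u_2\cdot\Sigma u_2 .
\]
The diagonal of $\Sigma$ vanishes, and its other entries join sites at distance at least $N_{m+1}$. After the rate is halved, its norm is therefore at most $e^{-\kappa N_{m+1}/c}$. We move this term into $R^+$. We replace $Y$ by $Y-\delta^2\hat Y(\xi)$. From now on the rate is a large absolute multiple of $\kappa'$, which is less than $\kappa/c$. At this rate a matrix on $\Lambda$ with bounded entries and range $N_{m+1}$ has norm at most $K^C$.

\emph{Step 2: Separating the new blocks.} Put $\Pi=-B_{21}B_{11}^{-1}$ and
\[
x^+=x_2+\Pi x_1,\qquad w^+=w_2+\Pi w_1,\qquad\pi=B_{11}^{-1}w_1 .
\]
The variables $(x_1,\pi)$ are canonical and commute with $(x^+,w^+)$. The bracket $\{x^+,w^+\}=B^+$ is the Laplacian of the new blocks, and $T=T^++\frac12\pi\cdot B_{11}\pi$. The entry $\Pi_{ij}$ is the hat function which equals one at $i$, vanishes at the other links of $\Lambda''$, and is linear in the mass in between. Hence it has range $N_{m+1}$, and
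\begin{equation}\label{hat}
0\le\Pi_{ij}\le(|j-i'|+c)/N_{m+1}\qquad(i'\in\Lambda'',\ i'\ne i).
\end{equation}
Let $x_1^*(\xi)$ and $\bar x^+(\xi)$ be the values of $x_1$ and $x^+$ at the solution of \eqref{tune}. We apply the time-one flow of $\pi\cdot x_1^*(\xi)$, which translates $x_1$, and put $X^+=x^+-\bar x^+(\xi)$. Then $u_1=x_1$ and $u_2=X^+-\Pi x_1$.

There are no terms of weight one, by \eqref{tune} and because $Z$ is even in $w$. With $\tilde\eta=\eta(1+\Pi\eta)^{-1}$ we have $u_1-\eta u_2=(1+\eta\Pi)(x_1-\tilde\eta X^+)$. The flow of $\pi\cdot\tilde\eta X^+$ maps
\[
x_1\mapsto x_1+\tilde\eta X^+,\quad w^+\mapsto w^+-B^+\tilde\eta^T\pi,\quad T^+\mapsto T^+-\pi\cdot\tilde\eta w^++\tfrac12\pi\cdot\tilde\eta B^+\tilde\eta^T\pi .
\]
Let $\mu$ be the value of $\partial_w^2Z$ at the solution. Apart from $T^+$ and the term linear in $Y$, the terms of weight two are now
\[
\tfrac12x_1\cdot\tilde\cH x_1+\tfrac12\pi\cdot G\pi+\pi\cdot G_1w^++\tfrac12w^+\cdot\mu_{22}w^+,
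\]
where
\[
\tilde\cH=\delta(\diag\Gamma+O(hK^C)),\qquad G=B_{11}+O(hK^C/N_m),\qquad G_1=O(hK^C).
\]
Since $\|B_{11}^{-1}\|\le N_mK^C$, the matrix $G$ is invertible. The flow of $x_1\cdot G^{-1}G_1w^+$ fixes $x_1$, $w^+$ and $T^+$, and maps $\pi$ to $\pi-G^{-1}G_1w^+$. It removes the mixed term and gives
\[
\mu^+=\mu_{22}-G_1^TG^{-1}G_1=O(hN_m)+O(h^2K^CN_m)=O(hN_m).
\]

\emph{Step 3: Normal modes.} A constant linear canonical change of $(x_1,\pi)$ in each new block turns both $\delta\diag\Gamma(0)$ and $B_{11}$ into $\Omega^0=(\delta/N_m)^{1/2}\diag\varpi(0)$. We attach the modes of a block to the sites of its links. Both $\tilde\cH$ and $G$ become $\Omega^0+(\delta/N_m)^{1/2}O(\varrho K^C)$. The flow of $\pi\cdot W(\xi)x_1$ replaces them by $e^{W^T}\tilde\cH e^W$ and $e^{-W}Ge^{-W^T}$.

Call a pair of modes \emph{near} if their blocks are fewer than $Q$ apart. We seek $W$, supported on near pairs, such that the two matrices have the same diagonal and all their near off-diagonal entries vanish. For $u\ne v$ the linearized equations involve
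\[
\Omega^0_uW_{uv}+\Omega^0_vW_{vu}\qquad\text{and}\qquad\Omega^0_vW_{uv}+\Omega^0_uW_{vu}.
\]
On the diagonal they involve $4\Omega_u^0W_{uu}$. By (H2), after division by $(\delta/N_m)^{1/2}$ the linearization has an inverse of norm at most $K^C$. The contraction principle yields $W=O(\varrho K^C)$. The other off-diagonal entries gain the factor $K^{-Q/c}$ when the rate is halved, and we move them into $R^+$.

Setting $z=(x_1+i\pi)/\sqrt2$ gives \eqref{Z2}. If the terms $O(hK^C)$ are omitted, then $W$ is block diagonal and the frequencies are exactly $(\delta/N_m)^{1/2}\varpi_u(\xi)$. The formula for $\Omega_u$ follows from the Lipschitz dependence of the fixed point on the data.

Each of the four flows is affine in $(x_1,\pi,X^+,w^+)$, with determinant one. Each shifts $\theta$ by a polynomial in these variables without constant term. All coefficients are bounded by $\delta^{-c}$. With radii $t=\delta^c$ their composition is therefore a substitution as in lemma \ref{calc}(b). This proves (i) and (ii).

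\emph{Step 4: The cubic terms.} At $z=0$ and $w^+=0$ we have $u_1=\eta u_2$ and $u_2=(1+\Pi\eta)^{-1}X^+$. As a function of $(u_2,Y)$, the part of weight three is $\sum_{\Lambda''}(a_iY_iu_i+\frac13g_iu_i^3)+O(h)$, at rate $\kappa/c$. Its terms involving two different links are thus $O(e^{-\kappa N_{m+1}/c})$ at rate $1/N_{m+1}$.

The matrix $\eta$ is $O(h)$ at a rate of at least $1/(cN_m)$. Hence, at rate $c/N_{m+1}$, the diagonal of $\Pi\eta$ is $O(h)$, and by \eqref{hat} its off-diagonal part is $O(hN_m/N_{m+1})$. This proves (iii).
\end{proof}

\section{Averaging}

\begin{Lemma}\label{average}
Let $H=T+Z+R$, where $Z$ is independent of $\theta$ and its terms of weight at most two have the form \eqref{Z2}. Use rate $\kappa'$, radius $8$ for $\xi$, and radius $t\le\delta_m$ for $X,w,Y,z$. Suppose that $Z$ and the brackets are bounded by $1/t$. Let $\cN=-\cN$ be a set of nonzero harmonics such that
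\[
\|(k\cdot\omega)^{-1}\|_{\operatorname{supp}k}\le1/t\qquad(k\in\cN).
\]
Let $\lambda=t^{c_0}$, with $c_0$ a large absolute constant, and suppose $\|R\|\le\lambda^3$.

Then a canonical transformation, which moves every variable by at most $\lambda^{1/4}$, brings $H$ into the form $T+\tilde Z+R^\sharp+R'$. Here $\tilde Z$ is normal, and $R^\sharp$ has no harmonics in $\cN\cup\{0\}$. With radius $4$ for $\xi$, the other radii $\lambda^2/2$, the width decreased by $2^{-m-3}$, and rate $\kappa'/C$,
\[
\|\tilde Z\|\le C/t,\qquad\|R^\sharp\|\le1,\qquad\|R'\|\le\lambda^{A^3}.
\]
The terms of $\tilde Z$ of weight at most three differ from the normal terms of $Z$ of weight at most three by at most $t^{-c}\|R\|$. All data, including $\cN$, may depend on an auxiliary parameter.
\end{Lemma}

\begin{proof}
Give $X$ and $z$ the radius $\lambda$, $w$ the radius $\lambda^{3/2}$, and $Y$ the radius $\lambda^2$. Then $P=Z-Z_2+R$ has norm at most $t^{-c}\lambda^3$. Put $H_0=T+Z_2$. On a series $\chi$ of harmonic $k$,
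\[
\{\chi,H_0\}=i(k\cdot\omega)\chi+\mathcal D\chi .
\]
The vector field $\mathcal D$ has $X$-component $w+B\mu^+w$, a $\theta$-component of weight two, and no other components. Thus $|\mathcal D|\le t^{-c}\lambda^{1/2}$. The product of the radii of two variables with nonzero bracket is at least $\lambda^{5/2}$. By lemma \ref{calc} and \eqref{tame}, the vector field of a Hamiltonian $\chi$ has relative size at most $t^{-c}\lambda^{-5/2}\|\chi\|$.

Suppose that $H=H_0+P^\flat+P$, where $P^\flat$ has no harmonics in $\cN$ and both $P^\flat$ and $P$ are bounded by $t^{-c}\lambda^3$. Initially $P^\flat=0$. Let $\Phi_s$ be the flow of $\chi=\sum_{k\in\cN}P_k/(ik\cdot\omega)$, and add the remaining harmonics of $P$ to $P^\flat$. In $H\circ\Phi_1$ the term $P$ is replaced by
\[
-\mathcal D\chi+\int_0^1\big\{P^\flat+P+(1-s)\{H_0,\chi\},\chi\big\}\circ\Phi_s\,ds,
\]
with the old $P^\flat$ and $P$ in the integrand. Its norm is at most $t^{-c}\lambda^{1/2}\|P\|\le\lambda^{1/4}\|P\|$. We repeat this $4A^3$ times, dividing the permitted loss of radii and width equally among the steps. This gives the decomposition and the bounds.

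If $R=0$, nothing depends on $\theta$, and the bracket of two terms of weight at least three has weight at least four. Moreover $\{H_0,\chi\}$ has no normal terms. So the normal terms of weight at most three do not change. In general, replace $R$ by $\zeta R$, with the auxiliary parameter $|\zeta|\le\lambda^3/\|R\|$, and apply the Schwarz lemma to $\tilde Z-Z_2$.
\end{proof}

\section{The first induction step}\label{first}

\begin{Lemma}
Statement $(\mathcal{IS})_1$ holds, with a single chart.
\end{Lemma}

\begin{proof}
\emph{Step 1: The pattern.} A \emph{molecule} is a maximal group of particles joined by stiff bonds. The ring consists of cells of $N_1=L+4$ particles. Each cell consists of a trimer, a dimer and $L-1$ single particles, in this order, joined by links. The links between a trimer and the following dimer form $\Lambda''$. The other $L$ links of each cell form $\Lambda'$. Let $X_i$ be the deviation of the distance between the centers of mass of the molecules adjoining link $i$, and let $w_i=\dot X_i$.

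The trimer has the modes $(-1,0,1)/\sqrt2$ and $(1,-2,1)/\sqrt6$, with frequencies $1$ and $\sqrt3$. The dimer has a mode of frequency $\sqrt2$. Let $z_1,z_3,z_2$ be the corresponding complex coordinates. Their contributions to the variance of the position of an end particle are
\[
S_1=|z_1|^2/2,\qquad S_3=|z_3|^2/(6\sqrt3),\qquad S_2=|z_2|^2/(2\sqrt2).
\]
In cell $j$ we attach these variables, and the three links adjoining the trimer or the dimer, to the site $jN_1$. The other links are attached to sites in their natural order and spacing. From the energy we subtract $b^2\sum X_i$. This does not affect the dynamics, since $\sum X_i$ differs by a constant from the length of the ring.

\emph{Step 2: Fast averaging.} By \eqref{normal} the quadratic part of the energy is $T+\sum(|z_1|^2+\sqrt2|z_2|^2+\sqrt3|z_3|^2)$. We bring the terms of degree $3,\dots,D$ into normal form by Birkhoff's procedure. Inductively, a term of degree $n$ involves only sites within distance $cn$ of each other. Since $L\gg D$, it involves the variables $z$ of at most one cell. The numbers $1,\sqrt2,\sqrt3$ are rationally independent, and $w\cdot\partial_X$ is nilpotent on polynomials and preserves sites. Hence the homological equations can be solved.

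Fix $c_1$ so small that the distance factor of a term of degree $n$ at rate $\kappa_0$ is at most $b^{-n/1000}$. Lemma \ref{calc} applies to the flows with radii $b^{1/2}$. We obtain $H=T+Z+R$, where $\|R\|\le Cb^{D/4}$ with radii $b^{3/4}$, and
\begin{equation}\label{BNF}
Z=\sum(|z_1|^2+\sqrt2|z_2|^2+\sqrt3|z_3|^2)+\sum_i\big(\tfrac13X_i^3+(S^{(i)}-b^2)X_i\big)+Z^{(4)}+\dots+Z^{(D)} .
\end{equation}
Here $S^{(i)}$ is the sum of the variances of the molecules adjoining link $i$, and $Z^{(n)}$ is normal of degree $n$.

In each cell we pass to the angles of $z_1,z_2,z_3$ and write
\[
S_1=b^2(\phi_j/2+\psi_j),\qquad S_3=b^2(\phi_j/2-\psi_j),\qquad S_2=b^2(1-\phi_j)+Y_j .
\]
The parameters $\xi$, of radius $16$, are $(\phi_j-\phi_j^0)/\varrho_0$ and $\psi_j/\varrho_0$. The numbers $\phi_j^0$, close to $\frac12$, are chosen in step 3. With width $\sigma_0$, the series substituted for $z$ have norm at most $CbK_0\le b^{3/4}$.

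Condition (H1) holds for $m=0$ with $a_i=g_i=1$. Along the $j$-th new block the values of $f_i$ are
\[
\phi_j-\hat Y_j,\quad1,\ \dots,\ 1,\quad1-\phi_{j+1}.
\]
So the $\varpi_u$ are the functions $\varpi_u(\phi_j,\phi_{j+1})$ of lemma \ref{spacer}.

The function $U$ is a polynomial in $b$, so the contraction which solves \eqref{tune} also expands the solution in powers of $b$. Put $\hat\omega_n=\partial Z/\partial S_n$ at the solution; this is a constant multiple of the frequency of $z_n$. By \eqref{BNF} and lemma \ref{twist}, in cell $j$,
\begin{equation}\label{fast}
\begin{gathered}
\hat\omega_2=\text{const}+b\sqrt{\phi_j}+O(b^2),\qquad\hat\omega_1=\text{const}+b\sqrt{1-\phi_j}+O(b^2),\\
\hat\omega_1-\hat\omega_3=\text{const}+b^2\big(2\tau\psi_j+\text{a function of }\phi_j\big)+O(b^3).
\end{gathered}
\end{equation}
The terms of order $b^2$ depend only on $(\phi_j,\psi_j)$, because $L$ is large. The expansions hold at rate one on a fixed neighborhood of $\phi=\frac12$, $\psi=0$, so they may be differentiated.

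\emph{Step 3: Choice of $\phi^0$.} Write a harmonic as $(k,l)$, where $k=(k^j)$, $k^j\in\Z^3$, refers to the angles and $l$ to the new modes. Let $\cN$ be the set of nonzero harmonics which have $\ell^1$-norm at most $Q_0$ and are supported in $Q_0$ consecutive cells. We take $\phi^0$ periodic with period $2Q_0$. The leading term of the divisor of $(k,l)\in\cN$ is as follows.
\begin{itemize}
\item If $\sum_jk^j\ne0$, it is a nonzero constant.
\item If $\sum_jk^j=0$ and $l\ne0$, it is $\sqrt b\,\sum l_u\varpi_u$.
\item Otherwise it is $b\sum_j\big(\frac{k^j_2}{2\sqrt2}\sqrt{\phi_j}+(\frac{k^j_1}2+\frac{k^j_3}{6\sqrt3})\sqrt{1-\phi_j}\big)$.
\end{itemize}
These are finitely many analytic functions of $(\phi_1,\dots,\phi_{2Q_0})$, and none vanishes identically; in the second case this follows from lemma \ref{spacer}. Choose $\phi^0$, independently of $b$, outside their zero sets. Then (H2) holds, and lemma \ref{release} applies. By its part (ii), the relative errors in the leading terms are $O(\varrho_0K_0^C)$. Hence the inverse divisors of the harmonics in $\cN$ have norm at most $b^{-2}$.

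\emph{Step 4: Non-degeneracy.} Let $(k,l)$ be real, and use maximum norms.

Suppose $|l|\ge b^2|k|$. Choose a new block $j$ in which $|l|$ is attained, and apply the derivative $\partial_{\phi_j}^n\partial_{\phi_{j+1}}$ given by lemma \ref{spacer}. It annihilates the functions $\varpi_u$ of all other blocks. The new modes therefore contribute at least $\sqrt b\,|l|/C$, while the angles contribute $O(b^3|k|)$.

Suppose $|l|<b^2|k|$. The new modes then contribute $O(b^{5/2}|k|)$ to every derivative. Choose a cell $j$ in which $|k|$ is attained, and write its contribution as $y_1\hat\omega_2+y_2\hat\omega_1+y_3(\hat\omega_1-\hat\omega_3)$. If $|y_1|+|y_2|\ge\sqrt b\,|k|$, then by \eqref{fast} either $\partial_{\phi_j}$ or $\partial_{\phi_j}^2$ gives at least $b^{3/2}|k|/C$. Otherwise $|y_3|\ge|k|/C$, and by A2 the derivative $\partial_{\psi_j}$ gives at least $b^2|k|/C$.

In each case, one derivative in $\xi$ is at least $b^4|(k,l)|$ on the whole cube.

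\emph{Step 5: Conclusion.} Apply lemma \ref{average} with $t=b^c$, and define $c_2$ by $s_1=\lambda^{10}$. Each monomial of $R^\sharp$ has degree greater than $Q_0$, or extends over a distance at least $Q_0N_1/4$. Passing to the width, radii and rate of $(\mathcal{IS})_1$ thus gains a factor $K_0^{-Q_0/C}$. This is at most $s_1^{2A^2}$ by the choice of $Q_0$, and (1) follows.

The terms of weight at most three are changed by at most $b^{-c}\|R^+\|$. This is at most $\delta_1^4$ when $D$ and $L$ are large absolute constants. Hence (2) follows from lemma \ref{release}(iii), and (3) follows from step 4.
\end{proof}

\section{The induction step $m\to m+1$}\label{step}

Fix a chart of $(\mathcal{IS})_m$. We omit the index $m$ from $s,\delta,h,K,\varrho$.

\medskip\noindent\emph{Step 1: New parameters.} Replace each $z_u$ by an angle and a parameter:
\[
z_u=\delta^{3/2}(1+\xi_u/8)^{1/2}e^{-i\theta_u}.
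\]
Suppose first that $m<m_*$. Let $\Lambda''$ be the links at the multiples of $N_{m+1}$, and let $\Lambda'$ be the others. In the $j$-th new block let $\Gamma_i^0$ be the stiffnesses of lemma \ref{block}, multiplied by $1+K^{-5}(j\bmod K_{m+1})$. For $i\in\Lambda'$ replace $Y_i$ by a parameter $\xi_i$, where
\[
Y_i=-\delta^2f_i/a_i,\qquad f_i=(\Gamma_i^0)^2(1+\varrho\xi_i)/(4g_i).
\]
Then $\Gamma_i=\Gamma_i^0(1+\varrho\xi_i)^{1/2}$.

By (1) and (2), the terms of $Z$ other than those of weight three in $(X,Y)$ contribute $O(\delta s^{-c})$ to $U$. Likewise $\partial_w^2Z=\mu+O(\delta s^{-c})$. Since $A_1$ is large, $\delta s^{-c}\le\delta^{1/2}\le h$, so (H1) holds. The number of new blocks is one or a multiple of $K_{m+1}$, and $K_{m+1}\le CK$. So (H2) follows from lemma \ref{block}. We apply lemma \ref{release}. By \eqref{tame}, $\|R^+\|\le Cs^{A^2}$.

If $m=m_*$, there is one link, and $w$, $B$ and $T$ vanish. We turn its variables $X,Y$ into parameters by dividing them by $\delta^3$. Thus for $m\ge m_*$ only $\theta$ and $\xi$ remain, and lemma \ref{release}(i) holds without any transformation.

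\medskip\noindent\emph{Step 2: Non-degeneracy.} We claim that for every real vector $(k,l)$, with $l$ referring to the new modes, there is a derivative of order between $1$ and $d$ such that
\begin{equation}\label{russ}
|\partial((k,l)\cdot\omega)|\ge\delta\,|(k,l)|_\infty\qquad\text{for }|\xi|\le1 .
\end{equation}
By lemma \ref{release}(ii), the old frequencies have changed by a family of norm $O(\delta s^{-c})$. This contributes at most $\delta^{1/2}|k|$ to each derivative.

If $|l|\le\delta^{-1/4}|k|$, we take the derivative given by (3). The new modes contribute at most $\delta^{1/5}|k|$. The total is at least $s|k|/2$, which suffices.

If $|l|>\delta^{-1/4}|k|$, we choose a new block in which $|l|$ is attained, and the link $i$ given by lemma \ref{block}. Then
\[
|\partial_{\xi_i}(l\cdot\Omega)|\ge(\delta/N_m)^{1/2}\big(\tfrac14\varrho K^{-12}-\varrho^2K^C-hK^C\big)|l|\ge s\,\delta^{1/2}|l| .
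\]
The old frequencies contribute at most $\delta^{3/4}|l|$. This proves \eqref{russ}.

\medskip\noindent\emph{Step 3: Subdivision.} Put $\gamma=\delta^{A_2}$, and let $\rho$ be the power of two in $(\gamma^3/2,\gamma^3]$. Divide the cube $|\xi|\le1-2^{-m}$ into cubes of side $2\rho$. For each center $\xi^*$ substitute $\xi^*+\rho\xi$ for $\xi$, and regard $\xi^*$ as an auxiliary parameter.

From now on $k$ denotes a full harmonic. Call $k\ne0$ \emph{short} if $|k|_\infty\le1/\delta$ and its support lies within distance $N_{m+2}$ of some site. Let $\cN(\xi^*)$ be the set of short harmonics with $|k\cdot\omega(\xi^*)|\ge\gamma$. For short $k$ we have
\[
\|k\cdot\omega-k\cdot\omega(\xi^*)\|_{\operatorname{supp}k}\le\rho\,\delta^{-c}\le\gamma^2 .
\]
Lemma \ref{average} therefore applies with $t=\gamma^5$. We choose $A$ so large that $s_{m+1}\le\lambda^{10}\delta\rho^d$.

Now decrease the width to $\sigma_{m+1}$, the radii other than that of $\xi$ to $s_{m+1}$, and the rate to $\kappa_{m+1}$. The monomials of $R_n^\sharp$ with $|k|_\infty>1/\delta$ or $d_n(M)>N_{m+2}$ gain a factor $\exp(-2^{-m-3}/\delta)$ or $e^{-K_{m+1}}$. Together they have norm at most $s^{2A^3}$. Every other monomial has a short harmonic, and its coefficient vanishes unless $|k\cdot\omega(\xi^*)|<\gamma$.

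\medskip\noindent\emph{Step 4: Excision.} Norms are taken with the supremum over $\xi^*$ inside the sum. There are therefore numbers $W_{n,k}\ge0$, \emph{independent of $\xi^*$}, with $\sum_kW_{n,k}\le1$, such that the $p$-th power of the norm of the rest of $R^\sharp_n$ is at most
\[
\sum_kW_{n,k}\,\mathbf 1\{|k\cdot\omega(\xi^*)|<\gamma\}.
\]
The sum runs over short harmonics supported within $N_{m+2}$ of $n$.

Let $\omega^{(n)}$ be obtained from $\omega$ by setting to zero all parameters at distance greater than $3N_{m+2}$ from $n$. For the harmonics in the sum, $|k\cdot(\omega-\omega^{(n)})|\le\delta^{-c}e^{-K_{m+1}}<\gamma$. Choose $\xi^*$ uniformly at random among the centers, so that its coordinates are independent. Define the events
\[
\mathcal B_n=\Big\{\sum_kW_{n,k}\,\mathbf 1\{|k\cdot\omega^{(n)}(\xi^*)|<2\gamma\}>s^2\Big\}.
\]
If the indicator equals one, then $|k\cdot\omega|<4\gamma$ on the whole small cube about $\xi^*$. Fix all coordinates except the at most $d$ which occur in the derivative \eqref{russ}. The sublevel set estimate bounds the expectation of the indicator by $C(\gamma/\delta)^{e_0}$, where $e_0$ depends only on $d$. This is at most $\delta^3$ by the choice of $A_2$.

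By Markov's inequality, $\mathcal B_n$ has probability at most $\delta^2$. It is independent of the family of all $\mathcal B_{n'}$ with $|n-n'|>6N_{m+2}$. By the local lemma with $x=\delta$,
\begin{equation}\label{LLL}
\text{no $\mathcal B_n$ occurs for a fraction at least $(1-\delta)^N$ of the centers.}
\end{equation}
We keep the charts which belong to these centers.

\medskip\noindent\emph{Step 5: Verification of $(\mathcal{IS})_{m+1}$.} For a retained center the rest of $R^\sharp$ has norm at most $s^{2/p}=s^{2A^3}$. The new remainder is thus at most $Cs^{2A^3}\le s_{m+1}^{A^2}$, and (1) holds.

Averaging changes the coefficients of weight at most three by at most $\lambda^{-c}s^{A^2}\le\delta_{m+1}^4$. We take $a_i^+(\xi^*)$ and $g_i^+(\xi^*)$ as the new constants, which causes an error $O(\rho)$. Since $h_{m+1}=h/\sqrt K$, we have $Ch/K\le h_{m+1}$ and $ChN_m\le h_{m+1}N_{m+1}$. Hence lemma \ref{release}(iii) and \eqref{tame} give (2). Statement (3) follows from \eqref{russ}, with the constant $\delta\rho^d/2\ge s_{m+1}$.

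On a new box the old variables $X,w,Y,z$ are $O(\delta)$. The rescaled parameters are moved by at most $\lambda^{1/4}<2^{-m-1}$, so they stay in the interior of their own small cube. The new boxes are therefore disjoint and contained in the old one. This completes the induction.

\chap{III}{The Thermodynamic Limit}

\section{Estimates on the measure}\label{meas}

Let $\mathcal V_m$ be the total volume of the boxes at stage $m$. The Jacobians in section \ref{first} are bounded above and below by exponentials in $N$. Hence $\mathcal V_1\ge e^{-C_*N}$, where $C_*$ may depend on $b$.

At stage $m$ the number of links and variables $z$ is at most $2N/N_{m-1}$. Only these are affected by the linear changes of variables, by the introduction of new parameters, and by the reduction of radii from $s_m$ to $s_{m+1}$. Each of them costs at most a factor $s_{m+1}^C$ in volume. Hamiltonian flows preserve volume. There are at most $N$ parameters, and they lose volume only through \eqref{LLL} and through the margin $2^{-m-1}$ in the definition of a box. Therefore
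\[
\frac1N\log\frac{\mathcal V_m}{\mathcal V_{m+1}}\le2\delta_m+2^{-m}+\frac{C\,|\log s_{m+1}|}{N_{m-1}} .
\]
The right side does not depend on $N$. It is summable, because $|\log s_{m+1}|=A^m|\log s_1|$ while $N_m$ grows faster than exponentially.

Let $\cK_N$ be the intersection over $m$ of the unions of the boxes. It is compact, and $\operatorname{vol}\cK_N\ge e^{-C_*N}$ with a larger constant $C_*$.

\section{Proof of the main theorems}

\begin{proof}[Proof of theorem \ref{T1}]
Part (b) was proved in section \ref{meas}.

For (a), each point of $\cK_N$ lies in a nested sequence of boxes. For $m>m_*$, the map from chart $m+1$ to chart $m$ is
\[
(\theta,\xi)\mapsto\big(\theta+O(\lambda^{1/4}),\ \xi^*+\rho(\xi+O(\lambda^{1/4}))\big).
\]
By Cauchy's estimates the errors are bounded in $C^1$ as well, with constants depending on the fixed number $N$. Both $\lambda^{1/4}$ and $\rho$ are summable in $m$. The compositions therefore converge uniformly to a map $\Psi(\theta)$ which does not depend on $\xi$. It is an embedding, since in a late chart its angular component is a small Lipschitz perturbation of the identity. Its image is the intersection of the boxes.

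In chart $m$ we have $\dot\xi=O(s_m)$ and $\dot\theta=\omega(\xi)+O(s_m)$. The oscillation of $\omega$ over the box, and its change from one stage to the next, are summable in $m$. So the frequencies converge to a vector $\omega^\infty$, and $\Psi(\theta+t\omega^\infty)$ solves \eqref{eq}. There is one angle for each stiff bond and one for each link but the last. This makes $N-1$ angles.

For (c), the bound on $r_n$ holds on the first box if $b$ is small. To bound the velocities, consider at each stage the block velocities. They are determined by $w$ and by the vanishing of the total momentum. A block velocity has nonzero bracket only with the variables $X$ of the two adjoining links, and these brackets are at most one in absolute value. So the flow of $\chi$ changes it by at most $2\sup|\partial\chi/\partial X|$. In step 2 of lemma \ref{release}, the velocities of an old block and of the new block containing it differ by at most $2\max|\pi|$.

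The changes therefore total $O(\sqrt b)$ in section \ref{first} and $O(\delta_m)$ at stage $m$. At stage $m_*$ the single block is at rest. Hence all molecules, and all particles, have velocities $O(\sqrt b)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{T2}]
Add a common velocity in $[-\varepsilon_0,\varepsilon_0]$ to the points of $\cK_N$. This gives an invariant subset of $\R^{2N}$ whose volume is bounded below by an exponential in $N$. Let $\mathbb P_N$ be its normalized Lebesgue measure, averaged over cyclic shifts. By Liouville's theorem $\mathbb P_N$ is stationary.

Fix a Gibbs state $\mathbb G$. Its one-site density is bounded below on bounded sets, so the relative entropy of $\mathbb P_N$ is at most $C_*'N$. Relative entropy with respect to a product measure is superadditive. By shift invariance, the marginal on $n\le N$ consecutive sites has relative entropy at most $2C_*'n$.

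Let $\cK$ be the set of initial values of solutions of the infinite chain which satisfy $|v_n|\le2\varepsilon_0$ and $\operatorname{dist}(r_n,\{r_0,r_*\})\le\varepsilon_0$ for all $n$ and all times. We may assume that $F$ is Lipschitz on these values. Then $\cK$ is compact in the product topology, and \eqref{eq} defines a continuous flow on it. By periodic extension, the $\mathbb P_N$ are measures on $\cK$.

Any weak limit point $\mathbb P$ is invariant under the flow and under shifts. It is regular, by lower semicontinuity of relative entropy. Every Gibbs state gives positive probability to $|v_0|>2\varepsilon_0$, so $\mathbb P$ is not a mixture of Gibbs states.
\end{proof}

\bigskip\begin{center}{\Large\bf Appendix}\end{center}

\section{The assumptions of theorem \ref{T1}}\label{ass}

Let $F(r)=r+\alpha r^2+\beta r^3$ with $\alpha^2>3\beta>0$. Then $F$ has a non-degenerate critical point $r_*$, and $F(r)-F(r_*)=\beta(r-r_*)^2(r-r_0)$ with $r_0\ne r_*$. So A1 holds. The normalization \eqref{normal} gives
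\[
F(r_*+u)=u^2+u^3,\qquad F(r_0+u)=u-2u^2+u^3 .
\]
Hence $\tau=-3331/20$, and A2 holds.

The next lemma explains the number $\tau$.

\begin{Lemma}\label{twist}
At $X=w=0$ and $S_2=0$, the contribution of one cell to $Z^{(4)}$ in \eqref{BNF} is a quadratic form in $(S_1,S_3)$. Its value at $(1,-1)$ is $\tau$.
\end{Lemma}

\begin{proof}
Let $x=\sqrt{2S_1}\cos\theta_1$ and $y=\sqrt{2S_3}\cos\theta_3$. The four bonds which touch the trimer are elongated by
\[
-x+y,\qquad x-3y,\qquad x+3y,\qquad-x-y .
\]
The quartic potential is $\frac12\beta_*(x^4+6x^2y^2+y^4)+\frac12\beta_0(x^4+54x^2y^2+81y^4)$. Its average at $(1,-1)$ is $-\frac32\beta_*+\frac{69}2\beta_0$.

By the second order averaging formula, the cubic potential contributes
\[
-\frac12\sum_{\text{modes}}\ \sum_\nu\frac{\langle f_\nu^2\rangle}{\omega^2-\nu^2}.
\]
Here $f$ is its derivative along a unit mode of frequency $\omega$, and $f_\nu$ is the component of $f$ of frequency $\nu$. For translations of molecules, $\omega=0$ and the term $\nu=0$ is omitted, since it is retained in \eqref{BNF}. The oscillating parts of $x^2$ and $y^2$ have $\nu^2=4$ and $12$, with mean squares $S_1^2/2$ and $S_3^2/2$. The product $xy$ has $\nu^2=4\pm2\sqrt3$, each with mean square $S_1S_3/2$. With $u=\alpha_0-1$ and $v=9\alpha_0-1$, the contributions at $(1,-1)$ are:
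\[
\begin{array}{l|c|c|c}
\text{mode}&\omega^2&f&\text{contribution}\\\hline
\text{trimer, first mode}&1&\sqrt2(ux^2+vy^2)&-(u-v)^2+u^2/6+v^2/22\\
\text{trimer, second mode}&3&4vxy/\sqrt6&4v^2/33\\
\text{trimer, translation}&0&-4xy/\sqrt3&-8/3\\
\text{particle on the left}&0&-(x-y)^2&-23/12\\
\text{dimer, translation}&0&(x+y)^2/\sqrt2&-23/24\\
\text{dimer, vibration}&2&-(x+y)^2/\sqrt2&13/40
\end{array}
\]
Their sum is $-\frac{151}3\alpha_0^2-\frac{10}3\alpha_0-\frac{293}{60}$.
\end{proof}

\section{The frequencies of two harmonic chains}

\begin{Lemma}\label{spacer}
Let $\varpi_1,\dots,\varpi_L$ be the nonzero frequencies of the free chain with masses $2,1,\dots,1,3$ and $L$ springs of stiffness $2\sqrt\phi,2,\dots,2,2\sqrt{1-\phi'}$. There are $d$, $C$ and a neighborhood of $(\frac12,\frac12)$, depending only on $L$, with the following property. For each $l\in\R^L$ there is $n$ with $1\le n<d$ such that
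\[
|\partial_\phi^n\partial_{\phi'}(l\cdot\varpi)|\ge|l|_\infty/C
\]
on that neighborhood.
\end{Lemma}

\begin{proof}
Let $x$ and $y$ be the first and last stiffness, and fix $y>0$. By analyticity and compactness it suffices to show that the functions $x\mapsto\partial_x\partial_y\varpi_j$ are linearly independent.

The numbers $\varpi_j^2$ are the roots of a polynomial $P_0(\zeta)+xP_1(\zeta)$. For $x>0$ they are the eigenvalues of a Jacobi matrix, so they are simple. Their derivatives in $x$ and $y$ are positive, because the end components of the eigenvectors do not vanish. Hence $P_0$ and $P_1$ are coprime. The polynomial is thus irreducible, and analytic continuation in $x$ permutes its roots transitively.

On the curve $P_0+xP_1=0$ we have $\partial_x\partial_y\varpi=\varpi\,G(\varpi^2)$ with a rational function $G$. At $x=0$ the roots are simple, and exactly one of them vanishes. For this root $\partial_y\varpi$ is positive for $x>0$ and tends to zero with $x$. So $G\not\equiv0$.

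Suppose that $\sum l_j\varpi_jG(\varpi_j^2)\equiv0$. Continue this identity so that $\varpi_j^2$ becomes the root which vanishes at $x=0$. A small loop around $x=0$ changes the sign of the $j$-th term and of no other. Hence $l_j=0$.
\end{proof}

\begin{Lemma}\label{block}
Let $K$ be large. Consider the free chain of $K$ unit masses with stiffnesses $\Gamma_1=\dots=\Gamma_{K-2}=1$ and $\Gamma_{K-1}=(1+K^{-2})^{-1}$. Its nonzero frequencies $\varpi_j$ lie in $[1/K,2]$ and are at least $K^{-2}$ apart. For every $l\in\R^{K-1}$ there is an $i$ such that
\[
|\partial(l\cdot\varpi)/\partial\Gamma_i|\ge K^{-12}|l|_\infty .
\]
\end{Lemma}

\begin{proof}
Write $\varpi^2=\zeta=2-2\cos q$. In a normal mode the tension of spring $i$ is $\sin iq$. The equation for the last spring is
\[
\chi(\zeta):=\frac{\sin Kq-K^{-2}\zeta\sin(K-1)q}{\sin q}=0 .
\]
This is a polynomial of degree $K-1$, bounded by $2K$ on $[0,4]$. Its roots are given by $q_j=\pi j/K+O(K^{-3})$, $1\le j<K$, which proves the first claim. At these roots $|\chi'(\zeta_j)|\ge1$, and
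\[
|\chi(4-\zeta_j)|=4K^{-2}\frac{|\sin(K-1)q_j|}{\sin q_j}\ge2K^{-2}.
\]
Write $\chi(\zeta)\chi(4-\zeta)=P(x)$ with $x=\cos2q$. Then $P$ has degree $K-1$, and $|P|\le4K^2$ on $[-1,1]$. Its roots $x_j=\cos2q_j$ are distinct, and $|P'(x_j)|\ge K^{-2}$.

By Markov's inequality for polynomials, $(1-x)P(x)/(x-x_j)$ is bounded by $8K^4$ on $[-1,1]$. It vanishes at $x=1$. It is therefore a combination of the functions $\sin^2iq$, $1\le i<K$, with coefficients $O(K^4)$. It vanishes at $x_k$ for $k\ne j$, and its absolute value at $x_j$ is at least $K^{-4}$. Consequently
\[
\max_i\Big|\sum_jy_j\sin^2iq_j\Big|\ge K^{-9}|y|_\infty/c\qquad\text{for all }y\in\R^{K-1}.
\]
First order perturbation theory gives
\[
\frac{\partial\varpi_j}{\partial\Gamma_i}=\frac{\varpi_j\sin^2iq_j}{2\Gamma_i^2n_j},\qquad n_j=\sum_i\frac{\sin^2iq_j}{\Gamma_i}\le2K .
\]
The second claim follows on taking $y_j=l_j\varpi_j/n_j$.
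\end{proof}

\end{document}
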